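\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sB}{\mathcal{B}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\nul}{null}

\title{Polynomial-Time Refutation of Random CSPs\\ Below the Spectral Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
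For every even $k\ge4$, we refute random not-all-equal $k$-SAT in polynomial time with $n^{k/2}/(\log n)^{2-4/k-o(1)}$ clauses. This is below the spectral threshold $n^{k/2}$, at a density where sum-of-squares of every constant degree fails. For almost all predicates whose sum-of-squares threshold is $n^{k/2}$, the saving is nearly quadratic: $n^{k/4+o(k)}$ clauses suffice. The hypergraph may be arbitrary, provided the literal signs are random. We obtain a similar saving for a family of ordering predicates. The algorithm combines a semidefinite program with Gaussian elimination. It rests on a method for finding, in any hypergraph, small sets of edges with many linear dependencies.
\end{abstract}

\section{Introduction}

A random constraint satisfaction problem (CSP) with $n$ variables and $m\gg n$ clauses is unsatisfiable with high probability. To refute it is to produce a proof of this fact. How many clauses a polynomial-time algorithm needs for this task is a basic question of average-case complexity, on which many hardness results depend \cite{Fei02}.

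\paragraph{The Spectral Threshold.}
Spectral and semidefinite methods refute every nontrivial Boolean CSP of arity $k$ with about $n^{k/2}$ clauses \cite{CGLS04,AOW15}. Fewer clauses can be traded for more time: about $n^{k/2}/\ell^{k/2-1}$ clauses suffice in time $n^{O(\ell)}$ \cite{RRS17,WEM19,GKM22,SH26}. In polynomial time, this trade-off saves only a constant factor.

For sum-of-squares (SoS) algorithms, the exponent is understood for every predicate. The exponent $k/2$ is needed exactly when the predicate accepts a \emph{parity class}, that is, all inputs of odd weight or all inputs of even weight \cite{Gri01,Sch08,AOW15,KMOW17}. Examples are $k$-SAT, and not-all-equal $k$-SAT (NAE-$k$-SAT) for even $k$.

\paragraph{Ordering CSPs.}
This theory has recently been extended to CSPs without literals \cite{CdX26}, and by Yu \cite{Yu26} to ordering CSPs. For an ordering predicate of coordinate degree $d$, Yu certifies in polynomial time that no ordering does noticeably better than a random one, given $\tilde O(n^{d/2})$ clauses. This task is called strong refutation. Yu also gives low-degree evidence that the exponent $d/2$ is optimal for it. These results extend the reach of the spectral threshold, and lead us to ask whether it also limits the original task of refuting satisfiability.

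\paragraph{Linear Algebra and Refutation.}
Two ways around the threshold are known. First, if the predicate implies a low-degree polynomial equation over a field, one can linearize and apply Gaussian elimination \cite{AL16}. This does not help for NAE-$k$-SAT. That predicate rejects only two points, so every nonzero multilinear polynomial vanishing on its accepted inputs has degree at least $k-1$.

Second, Feige, Kim and Ofek \cite{FKO06} showed that short refutations of random 3-SAT \emph{exist} with $O(n^{1.4})$ clauses. A spectral bound shows that a satisfying assignment must satisfy almost all clauses as parity equations, and many small inconsistent sets of equations show that this is impossible. No polynomial-time algorithm is known to find those sets.

\subsection{Our Contribution}

\begin{question}
Can a random CSP be refuted in polynomial time below its spectral threshold, when its predicate implies no useful polynomial equation?
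\end{question}

We show that it can. Random NAE-4-SAT is refutable in polynomial time with $n^2(\log\log n)^2/\log n$ clauses, and a polylogarithmic saving holds for every even $k$ (Corollary~\ref{cor:nae}). To our knowledge, all earlier polynomial-time algorithms for these problems need $\Omega(n^{k/2})$ clauses. No constant degree of SoS matches our bound (Theorem~\ref{thm:sos}). For most predicates that accept a parity class, the exponent itself drops, from $k/2$ to $k/4+o(k)$ (Corollary~\ref{cor:poly}). Both results come from one trade-off between time, density and the certified value (Theorem~\ref{thm:main}). Theorem~\ref{thm:ordering} gives an analogue for orderings.

We follow the outline of \cite{FKO06}, with larger inconsistent sets that can be found efficiently. Finding linear dependencies by fixing a set of vertices and looking for short cycles in the remaining graph is an idea from \cite{Fei08,AF09}. Running Gaussian elimination on a small, error-free subsystem is information set decoding \cite{Pra62}; see \cite{APY09} for deterministic versions and \cite{CSZ25} for sparse equations. For NAE-$k$-SAT these ideas alone stop at $n^{k/2}$, because the cycles cost a factor of $\log n$. Our main new step, the block construction of Section~\ref{sec:blocks}, reduces that factor to $\log\log n$.

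The method has two limits. It does not give strong refutation, so it is consistent with the lower bound of \cite{Yu26}. It also gives no improvement for $k$-SAT (Remark~\ref{rem:sat}).

\section{Preliminaries}

\subsection{Notation}

We write $z^A=\prod_{j\in A}z_j$, and $\log$ is the natural logarithm. The predicate and its arity $k$ are fixed, and $n$ is sufficiently large. ``With high probability'' means with probability $1-o(1)$ as $n\to\infty$.

A hypergraph is a list of edges, each a $k$-tuple of distinct vertices of $[n]$. Repeated edges are treated as different edges. We identify an edge with its incidence vector in $\FF_2^n$. The \emph{nullity} of a set $\sS$ of edges is
\[
\nul(\sS)=|\sS|-\dim\spn(\sS).
\]
For $Z\subseteq[n]$, let $\FF_2^Z$ be the space of vectors supported on $Z$.

\subsection{Tools}

\begin{theorem}[Matrix Rademacher Series \cite{Tro12}]\label{thm:tropp}
Let $A_i$ be real symmetric $D\times D$ matrices and let $\xi_i$ be independent uniform signs. Then
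\[
\Pr\Big(\Big\|\sum_i\xi_iA_i\Big\|\ge t\Big)\le 2D\exp\Big(-\frac{t^2}{2\|\sum_iA_i^2\|}\Big).
\]
\end{theorem}

The case $D=1$ is Hoeffding's inequality.

\begin{theorem}[Grothendieck Certificates \cite{AN06}]\label{thm:groth}
For an integer matrix $M$, let $\|M\|_{\infty\to1}$ be the maximum of $u^\top Mv$ over sign vectors $u,v$. A number between $\|M\|_{\infty\to1}$ and $2\|M\|_{\infty\to1}$ can be computed in polynomial time.
\end{theorem}

\begin{fact}[Moore Bound]\label{fact:moore}
A loopless multigraph with $n$ vertices and at least $2n$ edges has a cycle of length at most $2\log_2n+2$, which can be found in polynomial time. Two parallel edges count as a cycle.
\end{fact}

To see this, repeatedly delete vertices of degree at most two, and run breadth-first search in what remains.

\subsection{Random CSPs and Refutation}

Let $P:\{\pm1\}^k\to\{0,1\}$ be a predicate. An instance $\sI$ consists of edges $e_1,\dots,e_m$ and sign vectors $\sigma_1,\dots,\sigma_m\in\{\pm1\}^k$. Under an assignment $x\in\{\pm1\}^n$, the literals of clause $i$ are $z_i(x)=(\sigma_{i,j}x_{e_i(j)})_{j\in[k]}$. The value of the instance is
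\[
\val(\sI)=\max_x\frac1m\sum_{i=1}^mP(z_i(x)).
\]

\begin{definition}[Semirandom and $p$-Random Instances]
In a \emph{semirandom} instance, the hypergraph is arbitrary and all signs are independent and uniform. A \emph{$p$-random} instance is the special case in which each $k$-subset of $[n]$ is an edge independently with probability $p$, listed in a uniformly random order. We write $\overline m=p\binom nk$.
\end{definition}

An algorithm \emph{certifies} a statement if it never accepts an input for which the statement is false, and accepts a random input with high probability. It \emph{refutes} an instance if it certifies $\val(\sI)<1$. All our algorithms are deterministic.

\subsection{Forcing a Parity}

\begin{definition}\label{def:force}
The predicate $P$ \emph{forces parity in degree $r$} if there are a sign $\beta$ and a real multilinear polynomial $g$, of degree at most $r$ and with zero constant term, such that
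\[
g(z)\ \ge\ \one\{z^{[k]}\ne\beta\}\qquad\text{whenever }P(z)=1.
\]
\end{definition}

Such a predicate need not imply the equation $z^{[k]}=\beta$. The definition ensures that every $r$-wise uniform distribution on accepted inputs obeys this equation. It abstracts the 3XOR principle of \cite{Fei02,FKO06}, and $g$ plays the role of the separating polynomials of \cite{AOW15}.

\section{Main Results}

\subsection{Algorithms for Refutation}

Throughout, put
\[
\Lambda=\Big(\frac{n^{k-1}}{m}\Big)^{1/(k-2)},\qquad\text{so that}\qquad \frac mn=\Big(\frac n\Lambda\Big)^{k-2}.
\]

\begin{theorem}[Refutation by Forced Parities]\label{thm:main}
Fix $\alpha>0$ and an integer $h$ with $1\le h\le k/2-1$. Let $P$ force parity in degree $2h$. Suppose that
\[
n^{h+\alpha}\le m\le n^{k/2}\qquad\text{and}\qquad \sqrt{n^h/m}\le\delta\le(\log n)^{-2}.
\]
Then, for a semirandom instance with $m$ clauses, one can certify $\val(\sI)\le1-\delta$ in time
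\[
\poly(n)\cdot\exp\big(O(\delta\Lambda(\log\log n)^2)\big).
\]
In particular, semirandom instances can be refuted in polynomial time whenever
\begin{equation}\label{eq:threshold}
m\ \ge\ n^{\theta}\left(\frac{(\log\log n)^2}{\log n}\right)^{2-4/k},\qquad\text{where }\ \theta=h+2-\frac{2(h+1)}k .
\end{equation}
\end{theorem}

\begin{corollary}[Not-All-Equal SAT]\label{cor:nae}
For every even $k\ge4$, semirandom NAE-$k$-SAT can be refuted in polynomial time whenever
\[
m\ge n^{k/2}\left(\frac{(\log\log n)^2}{\log n}\right)^{2-4/k}.
\]
For $k=4$ and $m\ge n^{1+\alpha}$, it can be refuted in time $\poly(n)\exp(O((n^2/m)(\log\log n)^2))$.
\end{corollary}

For $k=4$, the known trade-off takes time $n^{O(n^2/m)}$ in this range. For predicates that reject more inputs, we save a power of $n$.

\begin{corollary}[Polynomial Savings]\label{cor:poly}
Semirandom instances can be refuted in polynomial time in the following cases.
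\begin{enumerate}
\item The arity $k$ is divisible by $6$, the predicate says that the number of true literals is not divisible by $6$, and $m\ge n^{k/3+4/3}$.
\item The arity $k$ is large, $P$ is a uniformly random predicate among those accepting a given parity class, and $m\ge n^{k/4+\sqrt{k\log k}}$. This holds with probability at least $1-2^{k+1}e^{-k^2/4}$ over $P$.
\end{enumerate}
\end{corollary}

All predicates in Corollary~\ref{cor:poly} accept a parity class. So for every constant $\epsilon>0$, SoS needs degree $n^{\Omega(1)}$ to refute their random instances with $n^{k/2-\epsilon}$ clauses \cite{Sch08,KMOW17}.

\begin{remark}\label{rem:sat}
The $k$-SAT predicate does not force parity in degree $k-2$, so it misses the hypothesis of Theorem~\ref{thm:main}. Indeed, it accepts the $(k-2)$-wise uniform distribution obtained by fixing a suitable parity of the first $k-1$ literals, and under this distribution $z^{[k]}$ is unbiased.
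\end{remark}

We now turn to orderings. For distinct reals $u,v,w$, let $c(u,v,w)=1$ if $(u,v,w)$ is a cyclic shift of an increasing triple, and let $c(u,v,w)=-1$ otherwise. A Boolean predicate $P$ defines an ordering predicate of arity $3k$,
\[
P^\circ(t_1,\dots,t_{3k})=P\big(c(t_1,t_2,t_3),\dots,c(t_{3k-2},t_{3k-1},t_{3k})\big).
\]
Its \emph{coordinate degree} is the least $d$ such that $P^\circ$ is, almost everywhere on $[0,1]^{3k}$, a sum of functions of at most $d$ coordinates. In the random model of \cite{Yu26}, each $3k$-subset of variables is chosen independently with probability $p$, and $P^\circ$ is applied to it in a uniformly random order.

\begin{theorem}[Ordering CSPs]\label{thm:ordering}
Let $P$ be a nonconstant predicate that accepts a parity class and forces parity in degree $2h$. Then $P^\circ$ has coordinate degree $d=2k$ and supports a $(d-1)$-wise uniform distribution on $[0,1]^{3k}$. Nevertheless, for a constant $C=C(P)$, its random instances can be refuted in polynomial time whenever $p\binom n{3k}\ge Cn^{2h+4}$.
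\end{theorem}

For the two families in Corollary~\ref{cor:poly}, this density is $O(n^{d/3+4})$ and $n^{d/4+o(d)}$ respectively. The strong refutation threshold of \cite{Yu26} is $n^{d/2}$.

\subsection{Lower Bound for Sum-of-Squares}

A degree-$w$ \emph{pseudoexpectation} is a linear functional $\pE$ on functions $\{\pm1\}^n\to\mathbb R$ of degree at most $w$, with $\pE1=1$ and $\pE f^2\ge0$ whenever $\deg f\le w/2$. The degree-$w$ \emph{SoS value} of $\sI$ is the maximum of $\pE[\frac1m\sum_iP(z_i(x))]$ over all such functionals.

\begin{theorem}[Constant Degree Fails]\label{thm:sos}
Let $k\ge3$ and let $P$ accept a parity class. Fix $\gamma>0$ and an even integer $w\ge2k$. If $\overline m\le n^{k/2}/(\log n)^\gamma$, then with high probability a $p$-random instance has degree-$w$ SoS value $1$.
\end{theorem}

With $\gamma=1/2$, this covers the density in Corollary~\ref{cor:nae}. We include a proof because the degree bound of \cite{KMOW17} loses a logarithmic factor and is vacuous at that density.

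\section{The Refutation Algorithm}

We attach to clause $i$ the equation $z_i(x)^{[k]}=\beta$. This is a linear equation over $\FF_2$ with coefficient vector $e_i$. In a semirandom instance, the right-hand sides are independent uniform bits. Let $\operatorname{wrong}(x)$ be the number of these equations that $x$ violates, and let $\operatorname{unsat}(x)$ be the number of clauses that $x$ violates. We certify an upper bound on $\operatorname{wrong}(x)$ in terms of $\operatorname{unsat}(x)$, and then a lower bound on $\operatorname{wrong}(x)$.

\subsection{Reduction to Parity Equations}

\begin{lemma}\label{lem:lowdeg}
Let $1\le j\le2h$, let $I_1,\dots,I_m\in[n]^j$ be arbitrary, and let $\xi_1,\dots,\xi_m$ be independent uniform signs. In polynomial time one can certify that
\[
\Big|\sum_{i=1}^m\xi_i\prod_{l=1}^jx_{I_i(l)}\Big|\le4\sqrt{n^hm}\qquad\text{for all }x\in\{\pm1\}^n.
\]
\end{lemma}

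\begin{proof}
Split each $I_i$ into its first $\lceil j/2\rceil$ entries $I_i'$ and its remaining entries $I_i''$. Define the matrix $M(I',I'')=\sum_{i:\,(I_i',I_i'')=(I',I'')}\xi_i$. It has at most $n^h$ rows and at most $n^h$ columns, and the left-hand side is at most $\|M\|_{\infty\to1}$. For fixed sign vectors $u,v$, the number $u^\top Mv$ is a sum of $m$ independent uniform signs. By Hoeffding's inequality and a union bound,
\[
\Pr\big(\|M\|_{\infty\to1}\ge2\sqrt{n^hm}\big)\le4^{n^h}\cdot2e^{-2n^h}=o(1).
\]
Now apply Theorem~\ref{thm:groth}.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $P$ force parity in degree $2h$. There is a constant $K=K(P)$ such that, for a semirandom instance, one can certify in polynomial time that
\[
\operatorname{wrong}(x)\le K\big(\sqrt{n^hm}+\operatorname{unsat}(x)\big)\qquad\text{for all }x.
\]
\end{proposition}

\begin{proof}
Write $g=\sum_{1\le|A|\le2h}\hat g(A)z^A$. For every $z\in\{\pm1\}^k$,
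\[
\one\{z^{[k]}\ne\beta\}\le g(z)+(1+\|g\|_\infty)(1-P(z)).
\]
Sum this over the clauses. For each nonempty $A$, the signs $\sigma_1^A,\dots,\sigma_m^A$ are independent and uniform, so Lemma~\ref{lem:lowdeg} bounds $\sum_iz_i(x)^A$. Hence $K=1+\|g\|_\infty+4\sum_A|\hat g(A)|$ works.
\end{proof}

\subsection{Small Subsystems with Large Nullity}

The following statement involves no randomness.

\begin{theorem}\label{thm:nullity}
Fix $k\ge3$ and $0<\alpha\le1$, and let $n^{1+\alpha}\le m\le n^{k/2}$. In any hypergraph with between $m/2$ and $m$ edges, one can find in polynomial time a set $\sS$ of edges with
\[
|\sS|\le C\Lambda\log\log n\qquad\text{and}\qquad\nul(\sS)\ge\frac{\Lambda\log\log n}{\log n},
\]
where $C=C(k,\alpha)$.
\end{theorem}

Here is the plan. For a suitable set $W$ of $O(\Lambda)$ vertices, there are at least $4n$ edges whose first $k-2$ vertices lie in $W$. Their last two vertices form a graph, and each cycle of this graph sums to a vector in $\FF_2^W$. Obtaining a dependency in this way takes $|W|$ cycles, and so about $\Lambda\log n$ edges. We instead choose $W$ so that $O(\Lambda)$ further edges determine all its variables from a much smaller set of seeds. Then we need only about as many cycles as there are seeds.

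The assumptions give $\sqrt n\le\Lambda\le n^{1-\alpha/(k-2)}$. Set
\[
s=\lceil16\Lambda\rceil,\qquad a=\left\lfloor\frac{\alpha}{6k^2}\cdot\frac{\log n}{\log\log n}\right\rfloor .
\]
It suffices to find $O(s\log\log n)$ edges of nullity at least $s/a$.

\subsubsection{Blocks}\label{sec:blocks}

\begin{definition}[Block]
A \emph{block} is a triple $(W,Z,\sB)$, where $W,Z\subseteq[n]$ and $\sB$ is a set of edges, such that
\[
|W|=s,\qquad|Z|\le2ks/a,\qquad|\sB|\le4s,\qquad\FF_2^W\subseteq\FF_2^Z+\spn(\sB).
\]
\end{definition}

We build blocks from a multigraph version of the K\H{o}v\'ari--S\'os--Tur\'an argument.

\begin{lemma}\label{lem:kst}
Let $\Gamma$ be a bipartite multigraph between $n$ \emph{centers} and $Q$ \emph{classes}. Let $a,b$ be positive integers and let $0<\rho\le1$. Suppose that $\Gamma$ has at least $8a\rho nQ$ edges, that $\rho Q\ge a$, and that $b\le\rho^{a+1}n$. Then one can find in polynomial time $ab$ edges that meet at most $b$ centers and at most $a$ classes.
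\end{lemma}

\begin{proof}
Call a center--class pair \emph{heavy} if it is joined by at least $a$ edges. Suppose first that heavy pairs carry at least half of the edges. Then some class has at least $4a\rho n\ge ab$ edges in heavy pairs. If this class lies in at least $b$ heavy pairs, take $a$ edges from each of $b$ such pairs. Otherwise take any $ab$ of its edges in heavy pairs.

In the remaining case, at least $4\rho nQ$ pairs are adjacent. Let $U_0$ be the set of centers adjacent to at least $2\rho Q$ classes. Then $4\rho nQ\le|U_0|Q+2\rho nQ$, so $|U_0|\ge2\rho n$. We choose $a$ classes one at a time. Suppose $j<a$ classes have been chosen, and let $U_j\subseteq U_0$ consist of the centers adjacent to all of them. Every center in $U_j$ is adjacent to at least $2\rho Q-a\ge\rho Q$ unchosen classes. So some unchosen class is adjacent to at least $\rho|U_j|$ of these centers, and we choose it next. At the end, $|U_a|\ge\rho^{a+1}n\ge b$. Take $b$ centers from $U_a$, and one edge from each of them to each chosen class.
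\end{proof}

\begin{lemma}\label{lem:block}
Suppose at least $m/4$ edges meet a set $Y\subseteq[n]$. Then one can find in polynomial time either a block with $W\subseteq Y$, or a set of at most $4s$ edges of nullity at least $s$.
\end{lemma}

\begin{proof}
Put $q=\lceil s/a^2\rceil$, and partition $[n]$ into $\lceil n/q\rceil$ parts of size at most $q$. In each edge meeting $Y$, designate one vertex of $Y$ as its \emph{leaf} and another vertex as its \emph{center}. The \emph{class} of the edge is the tuple of parts containing its other $k-2$ vertices. Joining the center of each edge to its class defines a bipartite multigraph with $Q=\lceil n/q\rceil^{k-2}$ classes. Since $\lceil n/q\rceil\le2a^2n/s\le a^2n/\Lambda$, we have
\[
n^{\Omega(1)}\le n/s\le Q\le a^{2k}m/n .
\]
Apply Lemma~\ref{lem:kst} with $\rho=(\log n)^{-3k}$ and $b=\lceil3s/a\rceil$. Its hypotheses hold for large $n$:
\[
8a\rho nQ\le8a^{2k+1}\rho m\le m/4,\qquad\rho Q\ge a,\qquad\rho^{a+1}n\ge\rho^{2a}n\ge n^{1-\alpha/k}\ge s\ge b.
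\]
We obtain a set $\sB$ of $ab$ edges, where $3s\le ab\le4s$.

Let $Z$ consist of the centers of these edges and all vertices in the parts named by their classes. Then
\[
|Z|\le b+a(k-2)q\le\frac{4s}a+\frac{2(k-2)s}a=\frac{2ks}a\le s.
\]
Every vertex of an edge of $\sB$, except possibly its leaf, lies in $Z$. Thus the unit vector of each leaf lies in $\FF_2^Z+\spn(\sB)$. If there are at least $s$ distinct leaves, any $s$ of them form the set $W$ of a block. Otherwise $\sB$ is supported on at most $2s$ vertices, so $\nul(\sB)\ge3s-2s=s$.
\end{proof}

\subsubsection{From Blocks to Dependencies}

\begin{proof}[Proof of Theorem~\ref{thm:nullity}]
Start with $Y=[n]$. While at least $m/4$ edges meet $Y$, apply Lemma~\ref{lem:block}. If it returns a set of nullity at least $s$, we are done. Otherwise record the block and remove its set $W$ from $Y$.

This produces at most $n/s$ blocks $(W_i,Z_i,\sB_i)$, and at least $m/4$ edges lie inside $\bigcup_iW_i$. By averaging, there are indices $i_1,\dots,i_{k-2}$ such that at least
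\[
\frac m4\Big(\frac sn\Big)^{k-2}=\frac n4\Big(\frac s\Lambda\Big)^{k-2}\ge4n
\]
edges $e$ satisfy $e(j)\in W_{i_j}$ for every $j\le k-2$. Let $W$, $Z$ and $\sB$ be the respective unions over these blocks. Then
\begin{equation}\label{eq:union}
|Z|\le2k^2s/a,\qquad|\sB|\le4ks,\qquad\FF_2^W\subseteq\FF_2^Z+\spn(\sB).
\end{equation}

From these edges, discard those in $\sB$. View each remaining edge $e$ as the graph edge $\{e(k-1),e(k)\}$. Using Fact~\ref{fact:moore} repeatedly, extract $y=|Z|+\lceil s/a\rceil$ edge-disjoint cycles. Their total length is $O(s\log n/a)=O(s\log\log n)$. This and $|\sB|$ are both $o(n)$, so at least $2n$ edges remain at every step.

Let $\sS$ consist of $\sB$ and the hyperedges on these cycles. It has $O(s\log\log n)$ edges. In the sum of the hyperedges on one cycle, the contributions of the last two positions cancel, so the sum lies in $\FF_2^W$. Delete one hyperedge from each cycle, and call the resulting set $\sS'$. By \eqref{eq:union}, every deleted hyperedge lies in $\FF_2^Z+\spn(\sS')$. Therefore
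\[
\dim\spn(\sS)\le|Z|+|\sS|-y,
\]
which gives $\nul(\sS)\ge y-|Z|\ge s/a$.
\end{proof}

\subsection{Certifying Many Violated Equations}

\begin{proposition}\label{prop:lower}
Fix $k\ge3$ and $\alpha>0$. Let $n^{1+\alpha}\le m\le n^{k/2}$ and $0<\zeta=O((\log n)^{-2})$. Consider $m$ parity equations on an arbitrary hypergraph, with independent uniform right-hand sides. One can certify that every assignment violates at least $\zeta m$ of them, in time
\[
\poly(n)\cdot\exp\big(O(\zeta\Lambda(\log\log n)^2)\big).
\]
\end{proposition}

\begin{proof}
We may assume $\alpha\le1$. Let $L=C\Lambda\log\log n$ and $\nu=\Lambda\log\log n/\log n$ be the two bounds in Theorem~\ref{thm:nullity}. Apply that theorem and remove the resulting edges, repeating as long as at least $m/2$ edges remain. We obtain at least $m/(2L)$ disjoint subsystems, each of size at most $L$ and nullity at least $\nu$. They depend only on the hypergraph.

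Let $\tau=\lceil2\zeta L\rceil$. Since $L=C\nu\log n$ and $\nu\ge\sqrt n/\log n$, we have $\tau=O(\nu/\log n)$. Divide each subsystem into $B=\lceil4\tau L/\nu\rceil$ groups, possibly empty, of at most $\nu/(2\tau)$ equations each. For every subsystem and every choice of $\tau$ groups, delete those groups and test the remaining equations by Gaussian elimination. Accept if every tested system is inconsistent.

Suppose the algorithm accepts. An assignment violating at most $\tau$ equations of a subsystem would satisfy one of the tested systems. So every assignment violates more than $\tau$ equations in each subsystem, and at least $\tau m/(2L)\ge\zeta m$ equations in total.

The number of tests is at most
\[
m\binom B\tau\le m(eB/\tau)^\tau\le m\exp(O(\tau\log\log n)),
\]
which gives the running time. Deleting an equation lowers the nullity by at most one, so each tested system has nullity at least $\nu/2$. Its right-hand side is uniform, so it is consistent with probability at most $2^{-\nu/2}$. Finally, $\log m+\tau\log\log n=o(\nu)$. By a union bound, the algorithm accepts with high probability.
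\end{proof}

\subsection{Finishing Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Proposition~\ref{prop:upper}, and run Proposition~\ref{prop:lower} with $\zeta=2K\delta$. If both accept, then every $x$ satisfies
\[
2K\delta m\le\operatorname{wrong}(x)\le K\big(\delta m+\operatorname{unsat}(x)\big),
\]
where we used $\sqrt{n^hm}\le\delta m$. Hence $\operatorname{unsat}(x)\ge\delta m$, as required.

For the last assertion, discard clauses until $m$ is the least integer satisfying \eqref{eq:threshold}. Since $h+1\le\theta\le k/2$, the first part applies with $\alpha=1/2$ and $\delta=\sqrt{n^h/m}$. For this choice,
\[
\delta\Lambda=\Big(\frac{n^\theta}m\Big)^{\frac k{2(k-2)}}\le\frac{\log n}{(\log\log n)^2},
\]
so the running time is polynomial.
\end{proof}

\subsection{Predicates that Force a Parity}

\begin{proof}[Proof of Corollary~\ref{cor:nae}]
The indicator that all coordinates of $z$ are equal is $2^{1-k}\sum_{|A|\text{ even}}z^A$. For even $k$, every accepted $z$ therefore satisfies
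\[
\one\{z^{[k]}\ne-1\}=\frac{1+z^{[k]}}2=-\frac12\sum_{\substack{0<|A|<k\\|A|\text{ even}}}z^A .
\]
So the predicate forces parity in degree $k-2$. Apply Theorem~\ref{thm:main} with $h=k/2-1$, for which $\theta=k/2$. When $k=4$ and $m\le n^2$, the choice $\delta=\sqrt{n/m}$ gives $\delta\Lambda=n^2/m$. For larger $m$, discard clauses.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
For the first family, let $t=\sum_j(1-z_j)/2$ count the true literals, and put
\[
g=\prod_{\substack{1\le j\le k\\j\text{ odd}}}(t-j)\cdot\prod_{\substack{1\le j\le k\\j\equiv3\ (\mathrm{mod}\ 6)}}(t-j).
\]
This polynomial has degree $2k/3$ and vanishes for odd $t$. The odd parity class is $(k-1)$-wise uniform, so the multilinear form of $g$ has zero constant term. At the accepted even values $t=2,4,8,10,\dots$, it is a nonzero integer. Between two consecutive such values it has exactly two roots, counted with multiplicity, so its sign is the same at all of them. Thus $g$ or $-g$ satisfies Definition~\ref{def:force}. Taking $h=k/3$ gives $\theta=k/3+4/3-2/k$.

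For the second family, let $P$ accept every $z$ with $z^{[k]}=\beta$. Let $\Omega$ be the other parity class. The set $F$ of rejected inputs is a uniformly random subset of $\Omega$. Put $r=\lfloor k/2-\sqrt{k\log k}\rfloor$ and
\[
\phi(z)=2^{-(k-1)/2}\,(z^A)_{|A|\le r}\in\mathbb R^D .
\]
Hoeffding's bound on the binomial tail gives $D\le2^k/k^2$, so $\|\phi(z)\|^2\le2/k^2$. Since $2r<k$, we have $\sum_{z\in\Omega}\phi(z)\phi(z)^\top=I$. Hence
\[
\sum_{z\in F}\phi(z)\phi(z)^\top=\frac12I+\frac12\sum_{z\in\Omega}\xi_z\phi(z)\phi(z)^\top
\]
for independent uniform signs $\xi_z$. By Theorem~\ref{thm:tropp}, the last sum has norm less than $1$ with probability at least $1-2^{k+1}e^{-k^2/4}$. In that event, the vectors $\phi(z)$ with $z\in F$ span $\mathbb R^D$.

Define $g=0$ outside $\Omega$ and $g=1$ on $\Omega\setminus F$. Choose its values on $F$ so that $\sum_{z\in\Omega}g(z)\phi(z)=0$. Then $\hat g(A)=0$ for all $|A|\le r$. Because $g$ is supported on $\Omega$, we also have $\hat g([k]\setminus A)=-\beta\hat g(A)$. So $g$ has zero constant term and degree at most $k-r-1\le k/2+\sqrt{k\log k}$, and it satisfies Definition~\ref{def:force}. We may take $h\le k/4+\frac12\sqrt{k\log k}+1$. For large $k$, this gives $h\le k/2-1$ and $\theta<h+2\le k/4+\sqrt{k\log k}$.
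\end{proof}

\subsection{Ordering Predicates}

\begin{proof}[Proof of Theorem~\ref{thm:ordering}]
Given an ordering, let $y_{uv}=1$ if $u$ precedes $v$, and let $y_{uv}=-1$ otherwise. The cyclic orientation has two expressions:
\begin{equation}\label{eq:cyc}
c(u,v,w)=y_{uv}+y_{vw}+y_{wu}=-y_{uv}\,y_{vw}\,y_{wu}.
\end{equation}
The first shows that $P^\circ$ has coordinate degree at most $2k$.

Let $\Pi$ be the product of the $k$ orientations in $P^\circ$. Any set of at most $2k-1$ coordinates omits two coordinates of some triple, and swapping those two negates $\Pi$. So $\Pi$ is orthogonal to every function of at most $2k-1$ coordinates. Under the uniform measure, the $k$ orientations are independent uniform signs. The inner product of $\Pi$ with $P^\circ$ is therefore $\hat P([k])$, which is nonzero because all rejected inputs have the same parity. Hence the coordinate degree is exactly $2k$. Moreover, one of the densities $1\pm\Pi$ is supported on accepted points, and both are $(2k-1)$-wise uniform.

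For the algorithm, regard the $y_{uv}$ with $u<v$ as $N=\binom n2$ Boolean variables. Condition on the sequence of unordered triples in each clause. Each input to $P$ is then the orientation of a fixed triple, multiplied by an independent uniform sign. By the first expression in \eqref{eq:cyc}, a monomial $z^A$ of $g$ expands into $3^{|A|}$ monomials of degree $|A|$ in the variables $y$. Apply Lemma~\ref{lem:lowdeg} to each of them, as in Proposition~\ref{prop:upper}. This certifies that an ordering satisfying all $m$ clauses violates $O(\sqrt{N^hm})$ of the equations $z_i^{[k]}=\beta$.

By the second expression in \eqref{eq:cyc}, these equations are linear over $\FF_2$ in $N$ unknowns, with independent uniform right-hand sides. Form $\lfloor m/(2N)\rfloor$ disjoint batches of $2N$ equations. Each batch is consistent with probability at most $2^{-N}$. So Gaussian elimination certifies that every ordering violates at least $\lfloor m/(2N)\rfloor$ equations. The two bounds conflict once $m$ exceeds a large constant times $N^{h+2}$. For large $C$, this holds with high probability by Chernoff's bound.
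\end{proof}

\section{Sum-of-Squares Lower Bound}

\subsection{Reduction to Derivation Width}

A \emph{width-$w$ derivation} from a system of equations $x^{S_i}=b_i$ is a sequence of equations of this form, each on at most $w$ variables. Each is an input equation or the product of two earlier equations, reduced using $x_j^2=1$.

\begin{theorem}[\cite{Gri01,Sch08}]\label{thm:width}
Let $w$ be even and at least the size of every $S_i$. If no width-$w$ derivation contains $1=-1$, then some degree-$w$ pseudoexpectation satisfies $\pE x^{S_i}=b_i$ for all $i$.
\end{theorem}

Suppose $P$ accepts the class $z^{[k]}=\beta$, and that we have such a functional for the equations $z_i(x)^{[k]}=\beta$. The function $(1-\beta z^{[k]})/2$ is the sum of $1-P(z)$ and another $\{0,1\}$-valued function of $z$. Each summand equals its own square, so it has nonnegative pseudoexpectation when $w\ge2k$. Their sum has pseudoexpectation zero, so $\pE P(z_i(x))=1$ for every $i$. It thus suffices to rule out width-$w$ derivations of $1=-1$.

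\subsection{Counting Separable Hypergraphs}

In this section edges are unordered, and hypergraphs have no isolated vertices. A hypergraph is \emph{$b$-separable} if every set $X$ of at least two of its edges splits into two parts, each with at least $|X|/3$ edges, that have at most $b$ vertices in common.

\begin{lemma}\label{lem:count}
There are at most $C^t$ isomorphism types of $b$-separable $k$-uniform hypergraphs with $t$ edges, where $C=C(k,b)$.
\end{lemma}

\begin{proof}
Let $f(t)$ be the number of types. Put $c=2b+1$ and $C=9^ck^{2b}$. We show by induction that $f(t)\le C^{t-1}t^{-c}$. This holds for $t=1$. For $t\ge2$, each type arises from two separable hypergraphs, each with at least $t/3$ edges, by identifying at most $b$ pairs of vertices. There are at most $t$ choices of the two sizes and at most $(kt)^{2b}$ identifications. Therefore
\[
f(t)\le t\,(kt)^{2b}\,C^{t-2}(t/3)^{-2c}=C^{t-1}t^{-c}.\qedhere
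\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sos}}

\begin{proof}
For a set $T$ of edges, let $V(T)$ be its vertex set and let $\partial T$ be its set of odd-degree vertices. Note that $|V(T)|\le(k|T|+|\partial T|)/2$. Put
\[
\mu=pn^{k/2}=O((\log n)^{-\gamma}),\qquad R=\left\lceil\frac{2w}\gamma\cdot\frac{\log n}{\log\log n}\right\rceil .
\]
A hypergraph with $t$ edges and $v$ vertices has at most $n^vp^t=n^{v-kt/2}\mu^t$ copies in expectation. We claim that two properties hold with high probability, for a suitable constant $K$ and $b=2K+3w$.
\begin{enumerate}
\item Every set $U$ of at most $3R$ edges has $|V(U)|\ge k|U|/2-K$.
\item No nonempty $b$-separable set $T$ has $\partial T=\emptyset$, and no $b$-separable set $T$ has both $|T|>R$ and $|\partial T|\le w$.
\end{enumerate}
For the first, there are at most $3R(3kR)^{3kR}=n^{O(1)}$ types with at most $3R$ edges. Each violating type has at most $n^{-K}$ expected copies, so a large constant $K$ suffices. For the second, Lemma~\ref{lem:count} bounds the expected number of violations by
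\[
\sum_{t\ge1}(C\mu)^t+n^{w/2}\sum_{t>R}(C\mu)^t=o(1),
\]
since $C\mu\le(\log n)^{-\gamma/2}$ and hence $(C\mu)^R\le n^{-w}$.

Assume both properties, and suppose that a width-$w$ derivation contains $1=-1$. Its $i$th equation is the product of the input equations in some set $T_i$ with $|\partial T_i|\le w$. Each $T_i$ is a single edge or the symmetric difference of two earlier sets. Let $T$ be the first set in the sequence that either has more than $R$ edges, or is nonempty with $\partial T=\emptyset$. Such a set exists because the derivation reaches $1=-1$. Then $|T|\le2R$, and all earlier sets have at most $R$ edges. We show that $T$ is $b$-separable, contradicting the second property.

Let $X\subseteq T$ with $|X|\ge2$, and let $S$ be the first set in the sequence with $|S\cap X|\ge|X|/3$. Whether $S$ is a single edge or a symmetric difference of earlier sets, we have $|S\cap X|\le2|X|/3$. In particular, $S$ precedes $T$, so $U=S\cup T$ has at most $3R$ edges.

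Every degree-one vertex of $U$ lies in $\partial S\cup\partial T$, so there are at most $2w$ of them. If $n_3$ vertices have degree at least three in $U$, then
\[
k|U|\ge2|V(U)|-2w+n_3 .
\]
The first property now gives $n_3\le2K+2w$. A vertex shared by $X\cap S$ and $X\setminus S$ either lies in $\partial S$, or has degree at least two in $S$ and hence at least three in $U$. So these two parts share at most $w+n_3\le b$ vertices. Thus $T$ is $b$-separable, which is the desired contradiction. Theorem~\ref{thm:width} completes the proof.
\end{proof}

\begin{thebibliography}{KMOW17}

\bibitem[AF09]{AF09} N.~Alon and U.~Feige. On the power of two, three and four probes. In \emph{SODA}, 2009.

\bibitem[AL16]{AL16} B.~Applebaum and S.~Lovett. Algebraic attacks against random local functions and their countermeasures. In \emph{STOC}, 2016.

\bibitem[AN06]{AN06} N.~Alon and A.~Naor. Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM J. Comput.}, 35(4), 2006.

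\bibitem[AOW15]{AOW15} S.~R. Allen, R.~O'Donnell, and D.~Witmer. How to refute a random CSP. In \emph{FOCS}, 2015.

\bibitem[APY09]{APY09} N.~Alon, R.~Panigrahy, and S.~Yekhanin. Deterministic approximation algorithms for the nearest codeword problem. In \emph{APPROX-RANDOM}, 2009.

\bibitem[CdX26]{CdX26} S.~O. Chan, T.~d'Orsi, and J.~Xu. Strongly refuting random CSP without literals. arXiv:2604.27336, 2026.

\bibitem[CGLS04]{CGLS04} A.~Coja-Oghlan, A.~Goerdt, A.~Lanka, and F.~Sch\"adlich. Techniques from combinatorial approximation algorithms yield efficient algorithms for random $2k$-SAT. \emph{Theoret. Comput. Sci.}, 329, 2004.

\bibitem[CSZ25]{CSZ25} X.~Chen, W.~Shu, and Z.~Zhou. Algorithms for sparse LPN and LSPN against low-noise. In \emph{COLT}, 2025.

\bibitem[Fei02]{Fei02} U.~Feige. Relations between average case complexity and approximation complexity. In \emph{STOC}, 2002.

\bibitem[Fei08]{Fei08} U.~Feige. Small linear dependencies for binary vectors of low weight. In \emph{Building Bridges}, Springer, 2008.

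\bibitem[FKO06]{FKO06} U.~Feige, J.~H. Kim, and E.~Ofek. Witnesses for non-satisfiability of dense random 3CNF formulas. In \emph{FOCS}, 2006.

\bibitem[GKM22]{GKM22} V.~Guruswami, P.~K. Kothari, and P.~Manohar. Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. In \emph{STOC}, 2022.

\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 259, 2001.

\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. In \emph{STOC}, 2017.

\bibitem[Pra62]{Pra62} E.~Prange. The use of information sets in decoding cyclic codes. \emph{IRE Trans. Inform. Theory}, 8(5), 1962.

\bibitem[RRS17]{RRS17} P.~Raghavendra, S.~Rao, and T.~Schramm. Strongly refuting random CSPs below the spectral threshold. In \emph{STOC}, 2017.

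\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem[SH26]{SH26} A.~Schmidhuber and M.~B. Hastings. The Kikuchi hierarchy is sharp for $k$XOR. arXiv:2607.29672, 2026.

\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12(4), 2012.

\bibitem[WEM19]{WEM19} A.~S. Wein, A.~El Alaoui, and C.~Moore. The Kikuchi hierarchy and tensor PCA. In \emph{FOCS}, 2019.

\bibitem[Yu26]{Yu26} X.~Yu. Strong refutation of random ordering CSPs. arXiv:2607.09410, 2026.

\end{thebibliography}

\end{document}
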